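\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\kb}[2]{|#1\rangle\langle#2|}
\title{Magnetic crystals: Fractional Hall conductance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct periodic potentials for which planar electrons with a screened Coulomb repulsion, in a strong constant magnetic field, have gapped ground states whose Hall conductance is any prescribed rational number. The result concerns the full many-body Schr\"odinger operator and is uniform in the size of the system.
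\end{abstract}

\section{Introduction}

The fractional quantum Hall effect \cite{TSG82,Lau83} is the best known consequence of letting electrons interact in a flat band. Much of its mathematical theory is conditional: if there are $q$ ground states and a gap above them, then the Hall conductance is a multiple of $1/q$ \cite{NTW85,AS85,HM15,BBDF21}. Weakly interacting band insulators give only integers \cite{GMP17}. Rigorous results on fractional states, such as \cite{LRY19,NWY21}, concern Laughlin's wave function or pseudopotential Hamiltonians defined inside the lowest Landau level. Solvable lattice models \cite{LBKS11} have many-body couplings made for the purpose. See \cite{DN26} for the present state of the continuum theory. We know of no earlier proof that a Schr\"odinger operator with a pair potential can have gapped ground states with non-integer Hall conductance.

A different line of work suggests a way in. Fefferman, Shapiro and Weinstein \cite{FSW24,FSW25} found that, in a constant magnetic field, the shape of two wells can be adjusted to reverse the sign of the tunneling amplitude between them, or to cancel it; see also \cite{B+26}. They proposed this as a route to flat bands, and so to strongly correlated matter. We show that the route reaches its goal. Control of one-particle tunneling, together with a fixed repulsion, produces every charge-conserving finite-range lattice Hamiltonian to any accuracy. In particular it produces fractional quantum Hall phases.

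We now fix the setting. The field strength is $1$, the magnetic momentum is $\cP=-i\nabla-\frac12z^\perp$, and the magnetic translations are $\widehat R^af(z)=e^{iz\cdot a^\perp/2}f(z-a)$. The lattice spacing $d$ always satisfies $d^2\in4\pi\mathbb N$, so that $n\mapsto\widehat R^{dn}$ is a representation of $\ZZ^2$. For $L\in\mathbb N$ and $\theta\in(\RR/2\pi\ZZ)^2$ put
\[
\mathfrak h_\theta=\{f\in L^2_{\rm loc}(\RR^2):\widehat R^{dLn}f=e^{i\theta\cdot n}f\text{ for all }n\in\ZZ^2\},
\]
identified with $L^2$ of a fixed square of side $dL$. The electrons are spinless, and their repulsion $w$ is even, is not almost everywhere zero, and obeys
\begin{equation}\label{eq:w}
0\le w(z)\le C|z|^{-1}e^{-\gamma|z|}\qquad\text{for some }\gamma>0.
\end{equation}
The Yukawa potential is an example. With $w_L=\sum_nw(\cdot+dLn)$, the $N$-electron Hamiltonian on $\bigwedge^N\mathfrak h_\theta$ is the form sum
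\begin{equation}\label{eq:H}
\mathbf H_\theta=\sum_{j=1}^N\big(\lambda(\cP_j^2-1)+v(z_j)\big)+\sum_{i<j}w_L(z_i-z_j).
\end{equation}
Here $2\lambda$ is the cyclotron energy. Let $E_1(N,\theta)\le E_2(N,\theta)\le\cdots$ be the eigenvalues. Suppose that $E_q<E_{q+1}$ for all $\theta$, and let $\mathsf P_\theta$ project onto the first $q$ eigenvectors. Following \cite{NTW85,AS85}, the \emph{Hall conductance}, in units of $e^2/h$, is the Chern number of this bundle divided by its rank:
\[
\sigma_H=\frac1q\cdot\frac1{2\pi i}\int\Tr\,\mathsf P_\theta\,d\mathsf P_\theta\wedge d\mathsf P_\theta .
\]

Our main result is the following.

\begin{thm}\label{thm:main}
Fix $w$ as in \eqref{eq:w}, a rational number $\sigma$, and an integer $m\ge2$ with $m\sigma\in8\ZZ$. There exist a spacing $d$, a real function $v_0\in C_c^\infty(B_1(0))$, an integer $n_\star$, and constants $\nu\in\RR$ and $c,\delta,\lambda_\star,L_\star>0$ with the following property. Let $\lambda\ge\lambda_\star$, $L\ge L_\star$, $N=n_\star L^2$, and
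\begin{equation}\label{eq:v}
v=\sum_{n\in\ZZ^2}v_0(\cdot-dn)+v',
\end{equation}
where $v'$ is any real $dL\ZZ^2$-periodic function with $\|v'\|_\infty\le\delta$. Then:
\begin{enumerate}
\item \emph{Degeneracy and gap}: For every $\theta$,
\[
E_{m^2}(N,\theta)-E_1(N,\theta)\le e^{-cL},\qquad E_{m^2+1}(N,\theta)-E_{m^2}(N,\theta)\ge c.
\]
\item \emph{Incompressibility}: $E_1(N',\theta)-E_1(N,\theta)\ge\nu(N'-N)+c$ for every $\theta$ and every $N'\neq N$.
\item \emph{Fractional Hall conductance}: The $m^2$ lowest states have $\sigma_H=\sigma$.
\end{enumerate}
\end{thm}

For example, $m=3$ gives nine ground states with $\sigma_H=8/3$, and $m=24$ allows $\sigma_H=1/3$.

\paragraph{Intuitive explanation of the mechanism.}
The product of two Landau orbitals oscillates with a wave vector determined by their separation. These are the phases exploited in \cite{FSW25}. They let a scalar potential address each tunneling amplitude separately, so we may choose both the orbitals of the lowest band and the hopping between them. We make the orbitals meet only at a few distant ``stations'', where they feel the repulsion. This gives programmable two-body terms, and virtual transitions turn these into arbitrary many-body terms. We program a $\ZZ_m$ gauge theory in which two fermion species, of charges $1-2/m$ and $-1-2/m$, fill bands of opposite Chern number. Their chiralities cancel, which makes a stability proof possible. Their Hall conductances do not cancel.

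\paragraph{Consequences and outlook.}
Since $v'$ is arbitrary, the degeneracy is not due to a symmetry, and it survives weak disorder. Theorem \ref{thm:univ} below, which applies to every finite-range model, may be useful for other phases. Theorem \ref{thm:main} is an existence result. The well $v_0$ is finely structured, need not have one sign, and comes with no useful bound. We prove nothing about the Laughlin state at $v=0$ or about the unscreened Coulomb tail. The conductance is the flux-averaged one defined above.

\paragraph{Organization of this paper.}
Section \ref{sec:road} divides the proof into six steps and deduces Theorem \ref{thm:main} from them. Section \ref{sec:impl} supplies the proofs. The appendices contain an estimate for the Coulomb singularity and the cluster expansion theorem that we use.

\paragraph{Notation and conventions.}
\begin{enumerate}
\item $\Lambda=(\ZZ/L\ZZ)^2$. Lattice distances are $\ell^1$ distances. At most $16^{k-1}$ connected sets of size $k$ contain a given site, so
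\begin{equation}\label{eq:entropy}
\sum_{X\ni x,\ X\text{ connected}}e^{-5|X|}\le1 .
\end{equation}
\item $\Pi$ projects onto the lowest Landau level. With $g_0=(2\pi)^{-1/2}e^{-|z|^2/4}$ and $g_a=\widehat R^ag_0$, we have $\Pi f\Pi=\frac1{2\pi}\int f(a)\kb{g_a}{g_a}\,da$.
\item $1_x$ is the indicator of the square of side $d$ centered at $dx$. For $A$ commuting with all $\widehat R^{dn}$, put $\|A\|_{(\beta)}=\sum_xe^{\beta|x|}\|1_0A1_x\|$. The same notation is used for convolution matrices on $\ZZ^2$. These are Banach algebra norms. Such operators, and the identities between them, pass to $\mathfrak h_\theta$ by summing over images.
\item $c^\dagger,c$ are fermionic creation and annihilation operators, $n_f=c^\dagger(f)c(f)$, and $\dG$ is second quantization. Tensor products over sites are graded.
\item Constants never depend on $L$ or $\theta$.
\end{enumerate}

\section{The proof of Theorem \ref{thm:main}}\label{sec:road}

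\subsection{Roadmap, Step 1: Lattice models and their realization}

A \emph{model} has a copy $\cH_x$ of a finite-dimensional space at each $x\in\ZZ^2$, with an integer charge $N_x$ whose parity is the grading. Its Hamiltonian $H$ is a translation-invariant, finite-range sum of self-adjoint charge-conserving terms. The model is \emph{fermionic} if $\cH_x$ is the Fock space of finitely many modes and $N_x$ is the particle number.

We define $H_\theta$ on $\Lambda$ by identifying an operator $O$ at $x+Ln$ with $e^{i\theta\cdot nN_x}Oe^{-i\theta\cdot nN_x}$ at $x$. Conjugation by $\exp(iL^{-1}\theta\cdot\sum_{x\in[0,L)^2}xN_x)$ gives the \emph{uniform gauge}. In it, each planar term is conjugated by $\exp(iL^{-1}\theta\cdot\sum_xxN_x)$. Thus
\begin{equation}\label{eq:uniform}
\text{in the uniform gauge, the terms of $H_\theta$ and $H_0$ differ by }O(1/L).
\end{equation}

Given commuting operators $K_x\ge0$, write $K_X=\sum_{x\in X}K_x$ and $K=K_\Lambda$. An \emph{interaction} is a sum $V=\sum_XV_X$ of even quadratic forms, indexed by connected sets $X\subset\Lambda$, where $V_X$ acts at the sites of $X$. We set
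\[
|V_X|=\|(1+K_X)^{-1/2}V_X(1+K_X)^{-1/2}\|,\qquad\|V\|_\kappa=\sup_Xe^{\kappa|X|}|V_X|.
\]
These norms do not increase when commuting positive operators are added to the $K_x$.

\begin{defn}\label{def:real}
A fermionic model $H$ is \emph{realizable} if for all $\kappa>0$ and $0<\varepsilon<\frac14$ there are $d,v_0,\nu$ and $u,\delta,\lambda_\star,L_\star>0$ such that, for $\lambda\ge\lambda_\star$, $L\ge L_\star$ and $v$ as in \eqref{eq:v}, the following objects exist.
\begin{itemize}
\item[(R1)] A copy $\mathcal E_x$ of a Fock space at each site, with a number-conserving operator $K_x\ge0$ and a unit vector $\Omega_x$ such that $K_x\Omega_x=0$ and $\Tr e^{-K_x}\le1+\varepsilon$.
\item[(R2)] Number-conserving interactions $V_\theta$ on $\bigotimes_x(\cH_x\otimes\mathcal E_x)$, continuous in $\theta$, with $\|V_\theta\|_\kappa\le\varepsilon$ and with $H^\sharp_\theta=K+H_\theta+V_\theta$ self-adjoint.
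\item[(R3)] Number-preserving isometries $J_\theta$ from the Fock space of $\mathfrak h_\theta$ into this space, continuous in $\theta$ on each sector, with $J_\theta^*H^\sharp_\theta J_\theta=(\mathbf H_\theta-\nu N)/u+\text{const}$. The range of $J_\theta$ reduces $H_\theta^\sharp$ and contains its spectral subspace for energies less than $1$ above the bottom.
\end{itemize}
\end{defn}

By (R1), $K_x\ge1$ on $\Omega_x^\perp$.

\subsection{Roadmap, Step 2: Control of tunneling and of two-body terms}

The first proposition is a weighted, periodic form of the density of Toeplitz operators; compare \cite{BC94}.

\begin{prop}\label{prop:toep}
Let $A=\Pi A\Pi$ be self-adjoint with $\|A\|_{(\beta)}<\infty$. For every $\eta>0$ there is a real $v_0\in C_c^\infty(B_1(0))$ with $\|\Pi\sum_nv_0(\cdot-dn)\Pi-A\|_{(\beta)}<\eta$.
\end{prop}

\begin{prop}\label{prop:base}
Every fermionic model of the form
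\begin{equation}\label{eq:base}
H=\dG(t)+\sum_\alpha c^\dagger(f_\alpha)c^\dagger(f'_\alpha)c(f'_\alpha)c(f_\alpha)+\mathrm{const},
\end{equation}
with finitely supported vectors $f_\alpha,f'_\alpha$, is realizable.
\end{prop}

\subsection{Roadmap, Step 3: All many-body terms}

\begin{thm}\label{thm:univ}
Every fermionic model is realizable.
\end{thm}

The proof adapts the perturbative gadgets of Oliveira and Terhal \cite{OT08}, in the extensive form of \cite{BDLT08}, to charge-conserving fermions. Related simulation results appear in complexity theory \cite{SV09,CMP18}. Here the parameters must not grow with the volume.

\subsection{Roadmap, Step 4: Stability under form-bounded perturbations}

Put a copy of $\CC^m$ on each positively oriented link $l$ of $\Lambda$, and regard it as belonging to the initial site of $l$. Its basis is labeled by $E_l\in\{0,\dots,m-1\}$, and $U_l$ raises $E_l$ by one modulo $m$. Let $\omega=e^{2\pi i/m}$. \emph{Pauli operators} are products of powers of the $U_l$ and the $\omega^{E_l}$; they commute up to scalars.

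The \emph{stabilizers} are $S_x=\omega^{\operatorname{div}E(x)}$ and the oriented product $B_x$ of the $U_l$ around the plaquette with lower left corner $x$. Their joint value $s_x\in\ZZ_m^2$ is the \emph{syndrome} at $x$. We use two standard facts about this toric code \cite{Kit03}. Each nonzero joint eigenspace of the stabilizers has dimension $m^2$. A Pauli operator that is supported in a square of side less than $L/2$ and commutes with all stabilizers is a phase times a product of stabilizers from that square and its neighbors.

Add a graded ``matter'' space at each site. We say that $K$ is of \emph{toric type with constant $D$} if
\[
K_x=\sum_s\one(s_x=s)\otimes K_x^s,\qquad\Tr e^{-K_x^s}\le D,
\]
where the $K_x^s$ are even matter operators, $K_x^s\ge1$ for $s\ne0$, and $K_x^0$ vanishes on a unit vector $\Omega_x$ and is at least $1$ on $\Omega_x^\perp$. In this setting a term $V_X$ may act on a link only if all stabilizers involving that link are indexed by $X$. Adding to $X$ its neighbors achieves this and multiplies $|X|$ by at most $9$.

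\begin{prop}\label{prop:stab}
There are $\kappa_0=\kappa_0(m)$ and $\varepsilon_0,c,L_0>0$, depending on $m$ and $D$, with the following property. If $K$ is of toric type, $\|V\|_{\kappa_0}\le\varepsilon_0$, $K+V$ is self-adjoint and $L\ge L_0$, then the $m^2$ lowest eigenvalues of $K+V$ lie within $e^{-cL}$ of each other. The rest of the spectrum lies at least $c$ above them.
\end{prop}

For bounded perturbations this is known \cite{BHM10,Kli10}. The higher Landau levels force us to allow form-bounded ones, for which we use Yarotsky's method \cite{Yar06}. We call the span of the $m^2$ lowest eigenvectors the \emph{low space}.

\subsection{Roadmap, Step 5: A lattice model with fractional conductance}

\begin{prop}\label{prop:model}
For $m,\sigma$ as in Theorem \ref{thm:main} there are a model $H^\sigma$, a finite-depth circuit $W$ of even gates, and an operator $K^\sigma$ of toric type with some constant $D$, such that for large $L$
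\begin{equation}\label{eq:model}
W^\dagger H_0^\sigma W=K^\sigma+V^\sigma+\mathrm{const},\qquad\|V^\sigma\|_{\kappa_0}\le\tfrac12\varepsilon_0(m,4D).
\end{equation}
For large $L$, the low spaces of $H^\sigma_\theta$ have charge $n_0L^2$, with $n_0$ a fixed integer, and form a bundle of Chern number $m^2\sigma$.
\end{prop}

We take $\varepsilon_0$ nonincreasing in $D$. The low space of $H^\sigma_\theta$ is then defined for all $\theta$, by \eqref{eq:uniform} and Proposition \ref{prop:stab}. Filling Chern bands with fractionally charged fermions is the idea of \cite{LBKS11}, and pairing opposite bands to prove stability appears in \cite{Has19}. The circuit $W$ does not conserve charge, so there is no conflict with the obstruction of \cite{KF20}.

\subsection{Roadmap, Step 6: Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Embed the site space $\cH_x$ of $H^\sigma$ in the Fock space $F_x$ of finitely many modes, so that the particle number is $N_x$ plus an even constant. Let $\pi_x$ project onto $\cH_x$, and let $\pi_X=\prod_{x\in X}\pi_x$. By Theorem \ref{thm:univ}, the fermionic model
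\[
\Delta'\sum_x(1-\pi_x)+\sum_X\pi_XH^\sigma_X\pi_X
\]
is realizable. Let $K,V_\theta,J_\theta$ realize it, with $\Delta',\kappa,\varepsilon$ to be chosen.

To recover a tensor product, put $\mathcal J_x=\CC\Omega'\oplus(F_x\ominus\cH_x)$ and fix an even unit vector $\psi_0\in\cH_x$. Define an isometry $j_x:F_x\to\cH_x\otimes\mathcal J_x$ by $j_x(\psi+\phi)=\psi\otimes\Omega'+\psi_0\otimes\phi$, for $\psi\in\cH_x$ and $\phi\perp\cH_x$. Let $\pi'_x$ project $\mathcal J_x$ onto $\Omega'$, and let $K'_x=\Delta'(1-\pi'_x)$. For $t_1,t_2\in[0,1]$ consider
\[
\widehat H=K+K'+H^\sigma_\theta+t_1\sum_X(\pi_X'-1)H^\sigma_{X,\theta}+t_2\sum_Xj_XV_{X,\theta}j_X^* .
\]
Pass to the uniform gauge on the factors $\cH_x$ and conjugate by $W$. These operations commute with $K+K'$ and enlarge supports by a bounded factor. For large $\Delta'$, the operator $K^\sigma+K+K'$ is of toric type with constant $4D$. The $t_1$ term has norm $O(1/\Delta')$. The $t_2$ term is as small as we please if $\kappa$ is large and $\varepsilon$ is small. By \eqref{eq:uniform} and \eqref{eq:model}, Proposition \ref{prop:stab} applies for all $\theta,t_1,t_2$ once $L$ is large. So the low space of $\widehat H$ depends continuously on these parameters, and its Chern number is constant.

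At $t_1=t_2=0$ this space is the low space of $H_\theta^\sigma$, tensored with the vectors $\Omega'$ and $\Omega_x$. First raise $t_1$ to $1$. Along this path $\widehat H$ commutes with each $\pi'_x$ and with the charge of the $\cH_x$, so the low space stays in the range of every $j_x$ and keeps its charge. Then raise $t_2$ to $1$. Along this path $\widehat H$ commutes with each $j_xj_x^*$, and on their joint range it conserves the particle number. At the end its restriction to that range is $H^\sharp_\theta$.

Thus $H^\sharp_\theta$ has $m^2$ low states below a uniform gap, with particle number $n_\star L^2$ and Chern number $m^2\sigma$. By (R3) the same holds for $\mathbf H_\theta-\nu N$ on the whole Fock space. This gives all three assertions.
\end{proof}

\section{Implementation of the roadmap of Section \ref{sec:road}}\label{sec:impl}

\subsection{Proof of Proposition \ref{prop:toep}}

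Let $\mathcal B$ be the Banach space of operators with finite norm $\sum_{y,y'}e^{\beta(|y|+|y'|)}\|1_yA1_{y'}\|$. Let $\mathcal T\subset\mathcal B$ be the closure of $\{\Pi f\Pi:f\in C_c^\infty(B_1(0))\}$. Approximate identities show that $\kb{g_a}{g_a}\in\mathcal T$ for $|a|<1$.

In complex notation, $e^{|a|^2/4}g_a(z)=g_0(z)e^{z\bar a/2}$. So if a bounded functional on $\mathcal B$ vanishes on $\mathcal T$, its value on $e^{(|a|^2+|b|^2)/4}\kb{g_a}{g_b}$ is an entire function of $(\bar a,b)$ that vanishes for $b=a$, $|a|<1$. Such a function is zero. By the Hahn--Banach theorem, $\mathcal T$ contains every $\kb{g_a}{g_b}$.

The operator $A_0=\Pi1_0A$ lies in $\mathcal B$, and
\[
A_0=(2\pi)^{-2}\iint\langle g_a,A_0g_b\rangle\,\kb{g_a}{g_b}\,da\,db .
\]
The integral converges absolutely in $\mathcal B$, by the Gaussian decay of $g_a$. Hence $A_0\in\mathcal T$. Finally, summing magnetic translates over $d\ZZ^2$ is a contraction from $\mathcal B$ to the norm $\|\cdot\|_{(\beta)}$, and it sends $A_0$ to $A$. Take the real part of an approximating symbol. \qed

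\subsection{Proof of Proposition \ref{prop:base}}

Put $\beta=10(\kappa+1)$. We choose, in this order, a small $\varrho$, a large $d$, a large $\mu$, the well $v_0$, and then $\lambda_\star\geq\mu$ and $\delta$.

We use the following remark throughout. Suppose that terms are indexed by at most six sites and have norm at most $\eta e^{-\beta\ell}$, where $\ell$ is the diameter of those sites. Attach each term to a union of shortest paths joining its sites. The result is an interaction with $\|\cdot\|_\kappa\le C_\kappa\eta$.

\paragraph{The band.}
In each cell place one \emph{station} for each mode and one for each term $\alpha$. The stations are at the points $d(x+\xi_j)$, where the $\xi_j\in(-\frac12,\frac12)^2$ are fixed and distinct. Let $g'_0$ be the normalized multiple of $(z_1+iz_2)g_0$. Put a magnetic translate of $g_0$ at every station, and also one of $g_0'$ at each station $\alpha$, covariantly under $d\ZZ^2$. As $d\to\infty$ the Gram matrix of these orbitals tends to the identity in $\|\cdot\|_{(\beta)}$. We orthonormalize them with its inverse square root.

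The matrix element of $w$ between four station orbitals decays exponentially in the diameter of the four stations. So, as $d\to\infty$, the pair interaction compressed to these orbitals converges in $\|\cdot\|_\kappa$ to its single-station part. This part vanishes at a station with one orbital. At a station $\alpha$ it is $U$ times the product of the two occupation numbers, where
\[
U=\frac12\iint w(z-z')\,|g_0(z)g_0'(z')-g_0'(z)g_0(z')|^2\,dz\,dz'>0 .
\]

Let $G=\sum_\alpha(\kb{f_\alpha}{f_\alpha}+\kb{f'_\alpha}{f'_\alpha})$, and choose $\varrho$ with $\varrho^2\|G\|_{(\beta)}<\frac12$. Send a lattice vector $\psi$ to the function $\varphi\psi$ whose coefficients are $\varrho\langle f_\alpha,\psi\rangle$ and $\varrho\langle f'_\alpha,\psi\rangle$ at station $\alpha$, and $(1-\varrho^2G)^{1/2}\psi$ at the remaining stations. Then $\varphi$ is an isometry into the lowest Landau level. The projection $P=\varphi\varphi^*$ has $\|P\|_{(\beta)}<\infty$.

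Put $u=\varrho^4U$. The pair interaction compressed to the range of $P$, divided by $u$, equals the quartic part of \eqref{eq:base} up to an error that tends to zero in $\|\cdot\|_\kappa$ as $d\to\infty$. The same holds on the twisted torus, by unfolding the integrals.

\paragraph{The other states.}
Let $Q_1=\Pi-P$, $Q_2=1-\Pi$, and $h=\cP^2-1+2\Pi$. Then $h\ge2$ and $h\ge\frac23\cP^2$. Let $O_x$ be the open square of side $2d$ centered at $dx$. Choose translates $\chi_x\in C_c^\infty(O_x)$ of one function, with $\sum\chi_x^2=1$ and with first and second derivatives $O(1/d)$.

Let $k_x$ be the form of $h$ restricted to $H_0^1(O_x)$, and put $k=\bigoplus_xk_x$. With the isometry $If=(\chi_xf)_x$, define
\[
\tilde k=IhI^*+(1-II^*)k(1-II^*).
\]
Then $\tilde k\ge2$ and $\tilde kI=Ih$. The operator $Y=kI-Ih$ has components $[h,\chi_x]$, restricted to $O_x$, and a direct computation gives
\[
k-\tilde k=(1-II^*)YI^*+IY^* .
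\]
The commutator $[\cP^2,\chi_x]$ is of first order in $\cP$, with coefficients $O(1/d)$. The kernel of $[\Pi,\chi_x]$ is $O(d^{-1}|z-z'|e^{-|z-z'|^2/4})$. Hence
\begin{equation}\label{eq:ims}
\|k_x^{-1/2}(k-\tilde k)_{xy}k_y^{-1/2}\|\le C_\beta\,d^{-1}e^{-\beta|x-y|}.
\end{equation}

Define the isometry $Jf=(\varphi^*f,IQ_1f,IQ_2f)$, and number its components $j=0,1,2$. Put $\nu=-\mu$. Since
\[
\lambda(\cP^2-1)+v-\nu=\tfrac\mu2hQ_1+\lambda hQ_2+Z,\qquad Z:=v+\mu P+\mu Q_2,
\]
$J$ intertwines this operator with $(0\oplus\frac\mu2\tilde k\oplus\lambda\tilde k)+JZJ^*$. Let $uH^\sharp_\theta$ be the second quantization of the latter on the twisted torus, plus the pair interaction $(J\otimes J)w_L(J\otimes J)^*$. Particles orthogonal to the range of $J$ do not interact and have energy at least $\mu$. So for $\mu\ge u$ the second quantization of $J$ satisfies (R3).

Let $\mathcal E_x$ be the Fock space of the components $j=1,2$ at $x$, and let $K_x=u^{-1}\dG(\frac\mu2k_x\oplus\lambda k_x)$. The Dirichlet heat semigroup is trace class and $k_x\ge2$, so (R1) holds for large $\mu$. It remains to bound $V_\theta=H_\theta^\sharp-K-H_\theta$. Its dependence on $\theta$ is through absolutely convergent sums over images, so it is continuous.

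\paragraph{One-body terms.}
We use $|\langle\psi,\dG(b)\psi'\rangle|\le\|a^{-1/2}b\,a'^{-1/2}\|\,\|\dG(a)^{1/2}\psi\|\,\|\dG(a')^{1/2}\psi'\|$ for positive $a,a'$ on the final and initial spaces of a block $b$. By \eqref{eq:ims}, replacing $\tilde k$ by $k$ costs $O(1/d)$, uniformly in $\mu$ and $\lambda$.

Once $\mu$ is fixed, Proposition \ref{prop:toep} provides $v_0$ for which $\Pi Z\Pi$, with $v'=0$, is as close as we please to $u\varphi t\varphi^*$. This produces the term $\dG(t)$. The remaining blocks of $JZJ^*$ have a leg in the component $j=2$, so they contribute $O(\lambda^{-1/2})$. The potential $v'$ contributes $O(\delta)$.

\paragraph{Two-body terms.}
Write the annihilation operator at $z$ as $\sum_{x,j}c_{xj}(z)$, according to the components of $J$. Insert $\chi_y^2(z)\chi_{y'}^2(z')$ in the pair interaction and expand. The terms with four legs of type $j=0$ were treated above. By the Cauchy--Schwarz inequality, each other term is bounded by the geometric mean of two quantities of the form
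\[
\mathcal Q=\iint w_L(z-z')\chi_y^2(z)\chi_{y'}^2(z')\,\|c_{x'j'}(z')c_{xj}(z)\psi\|^2\,dz\,dz'.
\]
Put $\mathsf e=\exp(-\beta|y-y'|-2\beta|x-y|-2\beta|x'-y'|)$. We claim that
\begin{equation}\label{eq:Q}
\mathcal Q\le C\mathsf e\|\psi\|^2\ \text{ if }j=j'=0,\qquad\mathcal Q\le C\mathsf e\,\mu^{-1}\langle\psi,(K_x+K_{x'})\psi\rangle\ \text{ otherwise},
\end{equation}
with $C$ independent of $\mu$ and $\lambda$.

For large $d$, translating $O_y$ and $O_{y'}$ into a fixed disc turns \eqref{eq:w} into the bound $Ce^{-\beta|y-y'|}/|z-z'|$. For $j=0$ the operator $\chi_y(z)c_{x0}(z)$ has norm at most $Ce^{-\beta|x-y|}$. For $j=1,2$ the map $\chi_yQ_j\chi_x$ has norm at most $Ce^{-\beta|x-y|}$, both on $L^2$ and from the form domain of $k_x$ to magnetic $H^1$. This is because $\Pi$ has a smooth Gaussian kernel and $Q_1=\Pi Q_1$. These facts give \eqref{eq:Q} directly when $j=0$ or $j'=0$. When $j,j'\ge1$ it follows from Lemma \ref{lem:pauli}, since magnetic and ordinary $H^1$ norms are equivalent on the fixed disc.

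So the remaining two-body terms contribute $O(\mu^{-1/2})$. Choosing the parameters in the stated order gives (R2). \qed

\subsection{Proof of Theorem \ref{thm:univ}}

Let $H_1$ be a fermionic model. Let $A_\alpha$, $C_\alpha=C_\alpha^\dagger$ and $Z_\alpha=Z_\alpha^\dagger$ be translation-invariant families of local number-conserving operators on its modes. For each $\alpha$ add two modes $a_\alpha,b_\alpha$, called a \emph{mediator}, and put
\begin{gather*}
\mathcal N=\tfrac12\sum(a_\alpha^\dagger a_\alpha+b_\alpha b_\alpha^\dagger),\qquad\mathcal X=\sum(A_\alpha a_\alpha^\dagger b_\alpha+\text{h.c.}),\\
\mathcal Y=\sum C_\alpha a_\alpha^\dagger a_\alpha,\qquad\mathcal Z=\sum Z_\alpha(a_\alpha^\dagger a_\alpha+b_\alpha^\dagger b_\alpha-1).
\end{gather*}

\begin{lem}\label{lem:gadget}
(a) If $H'=\Delta\mathcal N+\Delta^{1/2}(\mathcal X+\mathcal Z)+H_1$ is realizable for all large $\Delta$, then so is $H_1-\sum A_\alpha^\dagger A_\alpha$.

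(b) If $H'=\Delta\mathcal N+\Delta^{2/3}(\mathcal X+\mathcal Y)+\Delta^{1/3}\sum A_\alpha^\dagger A_\alpha+H_1$ is realizable for all large $\Delta$, then so is $H_1+\sum A_\alpha^\dagger C_\alpha A_\alpha$.
\end{lem}

\begin{proof}
Let $T=\sum(A_\alpha a_\alpha^\dagger b_\alpha-\text{h.c.})$, so that $[T,\mathcal N]=-\mathcal X$. Let $\eta=\Delta^{-1/2}$ in (a) and $\eta=\Delta^{-1/3}$ in (b). A $k$-fold commutator of $T$ with a term on $X$ has at most $\prod_{j<k}C(|X|+Cj)$ terms, each on at most $|X|+Ck$ sites. So for small $\eta$ the commutator series for $e^{\eta T}Ve^{-\eta T}$ converges. Its sum has norm at most $C\|V\|_{\kappa+7}$ in $\|\cdot\|_\kappa$, and its tail from order $k$ is smaller by a factor $O(\eta^k)$.

We move the mediators into the spaces $\mathcal E_x$ and add $\Delta\mathcal N$ to $K$. Their ground state, the \emph{vacuum}, has $a_\alpha$ empty and $b_\alpha$ filled. A bounded local term that annihilates the vacuum of its mediators from both sides now has norm $O(\Delta^{-1})$. A term whose vacuum expectation is zero has norm $O(\Delta^{-1/2})$.

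In case (a),
\[
e^{\eta T}H'e^{-\eta T}=\Delta\mathcal N+\Delta^{1/2}\mathcal Z+\big(H_1+\tfrac12[T,\mathcal X]+[T,\mathcal Z]\big)+O(\Delta^{-1/2}).
\]
The terms of $\mathcal Z$ annihilate the vacuum from both sides. The bracket has vacuum expectation $H_1-\sum A_\alpha^\dagger A_\alpha$. In case (b),
\begin{align*}
e^{\eta T}H'e^{-\eta T}={}&\Delta\mathcal N+\Delta^{2/3}\mathcal Y+\Delta^{1/3}\Big(\sum A_\alpha^\dagger A_\alpha+\tfrac12[T,\mathcal X]+[T,\mathcal Y]\Big)\\
&+\Big(H_1+\tfrac12[T,[T,\mathcal Y]]+\tfrac13[T,[T,\mathcal X]]+[T,\sum A_\alpha^\dagger A_\alpha]\Big)+O(\Delta^{-1/3}).
\end{align*}
The terms of $\mathcal Y$ annihilate the vacuum from both sides. The first bracket has vacuum expectation zero, and the second has $H_1+\sum A_\alpha^\dagger C_\alpha A_\alpha$.

In both cases the conjugate of $H'$ is $\Delta\mathcal N$, plus the claimed Hamiltonian, plus $O(\Delta^{-1/6})$ in $\|\cdot\|_\kappa$. These computations are local and conserve charge, so they hold on the twisted torus with $T_\theta$ in place of $T$. Fix $\Delta$ large. Realize $H'$ with $\kappa+7$ in place of $\kappa$ and a sufficiently small $\varepsilon$, and replace $J_\theta$ by $e^{\eta T_\theta}J_\theta$.
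\end{proof}

Call $\mathsf R=1-2n_f$ a \emph{reflection} if $f$ is a finitely supported unit vector. Reflections are self-adjoint unitaries. Together with $1$ they span the one-body operators, so they generate all local number-conserving operators. Let $\mathcal C_k$ be the class of models whose terms have the form $\operatorname{Re}(\zeta\mathsf R_1\cdots\mathsf R_j)$ with $\zeta\in\CC$ and $j\le k$. It suffices to realize every $\mathcal C_k$. Below, $t>0$ and $|\zeta|=1$, and we use one mediator for each term to be produced.

\emph{The class $\mathcal C_2$.} For $A=t(\mathsf R_1+\zeta\mathsf R_2)$ we have $-A^\dagger A=-2t^2-2t^2\operatorname{Re}(\zeta\mathsf R_1\mathsf R_2)$. The coupling $\mathcal X$ is a one-body operator plus terms $t'n_f(n_--n_+)$, where $t'>0$ and $n_\pm$ are the occupation numbers of an orthonormal basis of the mediator. Adding $t'n_f(n_++n_--1)$, which we put into $\mathcal Z$, turns such a term into $2t'n_fn_--t'n_f$. So $H'$ has the form \eqref{eq:base}, and Lemma \ref{lem:gadget}(a) applies.

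\emph{The class $\mathcal C_3$.} For $A=\mathsf R_1+\zeta\mathsf R_3$ and $C=t\mathsf R_2$,
\[
A^\dagger CA=t\mathsf R_1\mathsf R_2\mathsf R_1+t\mathsf R_3\mathsf R_2\mathsf R_3+2t\operatorname{Re}(\zeta\mathsf R_1\mathsf R_2\mathsf R_3).
\]
The first two summands are multiples of reflections, and we cancel them in $H_1$. Then $H'\in\mathcal C_2$, and Lemma \ref{lem:gadget}(b) applies.

\emph{The class $\mathcal C_k$, $k\ge4$.} Write a product of $k$ reflections as $\mathsf U^\dagger\mathsf U'$, with each factor of length at most $\lceil k/2\rceil$, and take $A=t(\mathsf U+\zeta\mathsf U')$. Since $\lceil k/2\rceil+1<k$, we have $H'\in\mathcal C_{k-1}$. Lemma \ref{lem:gadget}(a) and induction finish the proof. \qed

\subsection{Proof of Proposition \ref{prop:stab}}

Write $H=K+V$ and $\varepsilon=\|V\|_\kappa$. Constants $C$ depend only on $m$. We take $\kappa$ large depending on $m$, then a time step $\tau$ large depending on $D$, and then $\varepsilon$ small. We shall find $E\in\RR$ with
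\begin{equation}\label{eq:trace}
\Tr e^{-M\tau(H-E)}=m^2+O(e^{-cL}),\qquad M=L,\ 2L,\ 3L .
\end{equation}
This suffices. Indeed, let $x_i=e^{-L\tau(E_i-E)}$, where the $E_i$ are the eigenvalues. Then \eqref{eq:trace} gives $\sum x_i(1-x_i)^2=O(e^{-cL})$. So the $x_i<\frac12$ have sum $O(e^{-cL})$, and the others equal $1+O(e^{-cL/2})$. By \eqref{eq:trace} there are exactly $m^2$ of the latter. Taking logarithms proves the proposition.

\paragraph{One time step.}
For a family $\mathfrak F$ of connected sets with union $Y$, let
\[
\mathcal T(\mathfrak F)=\sum_{\mathfrak G\subset\mathfrak F}(-1)^{|\mathfrak F\setminus\mathfrak G|}\exp\Big(-\tau K_Y-\tau\sum_{X\in\mathfrak G}V_X\Big).
\]
It acts on the matter in $Y$ and on the at most $8|Y|$ links involved in the stabilizers of $Y$. We have $e^{-\tau H}=\sum_{\mathfrak F}\mathcal T(\mathfrak F)e^{-\tau K_{\Lambda\setminus Y}}$, and $\mathcal T(\mathfrak F)$ factorizes over the components of $\mathfrak F$ under overlap.

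Let $|z_X|\le r_X:=e^{-5|X|}/(8\tau|V_X|)$. By \eqref{eq:entropy}, $|\sum z_XV_X|\le(|Y|+K_Y)/8\tau$ as forms. So $K_Y+\sum z_XV_X$ is a holomorphic sectorial family with real part at least $\frac12K_Y-|Y|/\tau$. The trace-norm inequality $\|e^{A}\|_1\le\Tr e^{\operatorname{Re}A}$ holds for matrices \cite[Theorem IX.3.1]{Bha97}, and extends to this family by finite-dimensional approximation. It bounds the trace norm of the semigroup at time $\tau$ by $e^{C|Y|}$. Cauchy's formula in each $z_X$, with $r_X\ge2$, gives
\[
\|\mathcal T(\mathfrak F)\|_1\le e^{C|Y|}\prod_{X\in\mathfrak F}2/r_X .
\]
Let $\mathcal T_Y$ be the sum of $\mathcal T(\mathfrak F)$ over the connected families with union $Y$. Since $\prod_{X\subset Y}(1+e^{-5|X|})\le e^{|Y|}$, we get $\|\mathcal T_Y\|_1\le16\tau\varepsilon\,e^{-(\kappa-C)|Y|}$.

Let $p_x$ project onto $\ker K_x$. The operator $e^{-\tau K_x}-p_x$ has trace norm at most $CDe^{-\tau}$. Expand it, and each $\mathcal T_Y$, as a sum of at most $e^{C|Y|}$ operators
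\[
g\,\one(s_Y=\varsigma)\otimes\mathsf M,
\]
with $Y=\{x\}$ in the first case. Here $g$ is a Pauli operator commuting with all stabilizers outside $Y$, and $\mathsf M$ is an even matter operator obeying the same trace-norm bound. Call these operators \emph{blocks}. Then $e^{-\tau H}$ is a sum over families of disjoint blocks, with a factor $p_x$ at each uncovered site. For a small constant $\eta$ of our choice, the parameters can be fixed so that
\begin{equation}\label{eq:blocks}
\sum_{\text{blocks containing }x}\|\mathsf M\|_1e^{6|Y|}\le\eta .
\end{equation}

\paragraph{Polymers.}
Now $\Tr e^{-M\tau H}$ is a sum over configurations of blocks in $\Lambda\times\ZZ/M\ZZ$, whose points we call cells. Two blocks are adjacent if they lie in consecutive time slices and share a site. A \emph{polymer} $\gamma$ is a connected set of blocks. Let $|\gamma|$ be its number of cells, and let $b(\gamma)=\prod\|\mathsf M\|_1$. A block has at most $2|Y|$ adjacent cells, so induction on the depth of a spanning tree turns \eqref{eq:blocks} into
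\begin{equation}\label{eq:poly}
\sum_{\gamma\text{ containing a given cell}}b(\gamma)e^{5|\gamma|}\le\eta .
\end{equation}

The weight of a configuration is a matter trace times a link trace. Uncovered cells carry the rank-one projection onto $\Omega_x$, and all blocks are even. So the matter trace factorizes over polymers, and the factor of $\gamma$ is at most $b(\gamma)$ in modulus.

The labels $\varsigma$ fix the syndrome at each time, since it is zero on uncovered cells. The link trace vanishes unless the Pauli operators of each slice carry its syndrome to that of the next slice. This is a separate condition on each polymer, and we keep only the polymers that satisfy it. The link trace is then $\Tr(g\one(s=s^0))$, where $g$ is the time-ordered product of all Pauli operators and $s^0=\sum_\gamma s^0(\gamma)$ is the initial syndrome. Its modulus is at most $m^2$.

Call $\gamma$ \emph{small} if $|\gamma|\le L/100$, and let $\cL$ be the set of the other polymers. For small $\gamma$, the product of its Pauli operators is a phase times a product of nearby stabilizers. It therefore acts on the sector $s^0$ as a constant times a character of $s^0$. Also, $s^0(\gamma)$ is the syndrome of a partial product of these operators, and conjugating by that product removes $s^0(\gamma)$ from the projection. Pauli operators commute up to scalars, so these steps and the reordering of $g$ produce only phases that depend on one or two polymers. Hence the weight equals
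\begin{equation}\label{eq:weight}
\mathsf w(\cL)\prod_{\gamma\text{ small}}z(\gamma)\phi(\gamma,\cL)\prod_{\{\gamma,\gamma'\}\text{ small}}\phi(\gamma,\gamma'),
\end{equation}
where $\mathsf w(\emptyset)=m^2$, $|\mathsf w(\cL)|\le m^2\prod_{\gamma\in\cL}b(\gamma)$, $|z(\gamma)|\le b(\gamma)$ and $|\phi|\le1$. We set $\phi=0$ for overlapping or adjacent polymers.

Moreover, $\phi(\gamma,\cdot)$ may be taken to be $1$ when its second argument avoids the space-time cube of radius $10|\gamma|$ about $\gamma$. To see this, use cyclicity of the trace to start the time circle just before the cube. The Pauli operators of $\gamma$ commute with all others that occur during its lifetime, so they can be collected at one time. Their product then acts as a fixed scalar, because the nearby stabilizers all have the value $1$ there. Cyclicity also shows that $z$ and $\phi$, for small polymers, are invariant under time shifts.

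\paragraph{Summation.}
By the last paragraph, $\phi(\gamma,\gamma')\ne1$ forces $\gamma'$ to come within distance $C|\gamma'|$ of $\gamma$. So \eqref{eq:poly} gives
\[
\sum_{\gamma'}|z(\gamma')|\,|\phi(\gamma,\gamma')-1|\,e^{2|\gamma'|}\le C|\gamma|\sum_{\gamma'\text{ containing a given cell}}|\gamma'|^3b(\gamma')e^{2|\gamma'|}\le|\gamma| .
\]
Thus Theorem \ref{thm:KP} applies with $a(\gamma)=|\gamma|$, even after the activities are multiplied by $e^{|\gamma|}$.

Let $\Xi(\cL)$ be the sum over small polymers in \eqref{eq:weight}. The cluster sums for $\log\Xi(\cL)$ and $\log\Xi(\emptyset)$ differ only in clusters containing some $\gamma$ with $\phi(\gamma,\cL)\ne1$. By the same estimate, $|\Xi(\cL)/\Xi(\emptyset)|\le\prod_{\gamma\in\cL}e^{|\gamma|}$. Summing over $\cL$ with \eqref{eq:poly},
\[
\Tr e^{-M\tau H}=m^2\,\Xi(\emptyset)\big(1+O(ML^2e^{-L/100})\big).
\]
In $\log\Xi(\emptyset)$, clusters of total size at least $cL$ contribute $O(ML^2e^{-cL})$. For small $c$ the other clusters do not wind around the time circle. By invariance under time shifts they contribute $M$ times a number independent of $M$. Call the real part of this number $-\tau E$. Taking absolute values gives \eqref{eq:trace}. \qed

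\subsection{Proof of Proposition \ref{prop:model}}

\paragraph{The fermions.}
Put $\ell=-m\sigma/8\in\ZZ$ and $\beta=10(\kappa_0+1)$. Take a translation-invariant projection $\mathsf p$ on $\ell^2(\ZZ^2;\CC^n)$ with exponentially decaying kernel and Chern number $\ell$, for instance from copies of the two-band model of \cite{QWZ06}. Grouping large squares of sites into single sites, we may assume $\|\mathsf p\|_{(\beta)}<\infty$. We use two species $A,B$ of $n$ modes per site, with Pauli matrices $\sigma_y,\sigma_z$ acting on the species label. The unitary $\mathsf u=\exp(\frac{i\pi}2(1-\mathsf p)\otimes\sigma_y)$ satisfies
\[
\mathsf u^\dagger\big((1-2\mathsf p)\otimes\sigma_z\big)\mathsf u=-1\otimes\sigma_z .
\]
Approximate $1-2\mathsf p$ by a finite-range self-adjoint $\mathsf h$. The generator of $\mathsf u$ is a convergent sum of operators, each of which couples $A$ modes to $B$ modes along a translation-invariant matching. By truncation and Trotter's formula, $\mathsf u$ is approximated by a finite-depth circuit $\tilde{\mathsf u}$ of two-mode gates. So we can make
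\begin{equation}\label{eq:err}
\mathsf r=\tilde{\mathsf u}^\dagger(\mathsf h\otimes\sigma_z)\tilde{\mathsf u}+1\otimes\sigma_z
\end{equation}
a finite-range operator with $\|\mathsf r\|_{(\beta)}$ as small as we please, with $n$ fixed.

\paragraph{The gauge theory.}
Let $n_x=n_{A,x}+n_{B,x}$ be the number of fermions at $x$, and put $G_x=S_x\omega^{n-n_x}$. For each pair $x,y$ fix a shortest path, in a translation-invariant way. Let $U_{xy}=U_{yx}^\dagger$ raise the flux $E$ along it from $x$ to $y$. For a one-body operator $\mathsf b$ put $[\mathsf b]=\sum_{x,y}c_x^\dagger\mathsf b_{xy}U_{xy}c_y$. Its terms commute with all $G_x$ and $B_x$.

Add at each site a register with basis $|R\rangle$, $0\le R\le2n+4$. Let $\Theta_x$ project onto $G_x=1$, $R_x=0$. Define
\[
H^g=\Delta^2\sum_x\big(\one(R_x\ne0)+\one(G_x\ne1)\big)+\Big(\Delta\sum_x\one(B_x\ne1)+[\mathsf h\otimes\sigma_z]\Big)^{\Theta},
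\]
where the superscript means that each term is multiplied by the $\Theta_x$ at all sites of its plaquette or path. Let $W_1$ be the circuit that adds
\[
n+2+\lfloor(\operatorname{div}E(x)+n-n_x)/m\rfloor
\]
to each $R_x$, modulo $2n+5$. Our model is
\[
H^\sigma=W_1H^gW_1^\dagger,\qquad N_x=n_{A,x}-n_{B,x}+2R_x .
\]
The penalty terms are diagonal, so they conserve charge. Every other term conserves the numbers of $A$ and $B$ particles, and acts only where
\begin{equation}\label{eq:charge}
N_x=q_An_{A,x}+q_Bn_{B,x}+\tfrac2m\operatorname{div}E(x)+\mathrm{const},\qquad q_A=1-\tfrac2m,\quad q_B=-1-\tfrac2m .
\end{equation}
Divergences sum to zero, so these terms conserve charge too.

\paragraph{Reduction to toric type.}
Let $W_2$ be the second quantization of the circuit $\tilde{\mathsf u}$, with $U_{xy}$ inserted in the generator of each gate. Put $W=W_1W_2$, and
\[
K^\sigma_x=\Delta^2\big(\one(R_x\ne0)+\one(G_x\ne1)\big)+\Delta\one(B_x\ne1)+(n-n_{A,x})+n_{B,x}.
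\]
This is of toric type, with $D$ equal to the dimension of the matter space, which does not depend on $\Delta$ or $\tilde{\mathsf u}$. The gates of $W_2$ commute with $R_x$, $G_x$ and $B_x$. Dropping the projections $\Theta_x$ therefore costs $O(1/\Delta)$ in $\|\cdot\|_{\kappa_0}$.

Each hopping term, conjugated by $W_2$, is supported in a box of fixed size. If $B_x=1$ throughout that box, parallel transport in it is independent of the path, and the conjugation agrees with the one in \eqref{eq:err}. The discrepancy thus annihilates this subspace from both sides, and has norm $O(1/\Delta)$. We conclude that
\[
W^\dagger H_0^\sigma W=K^\sigma+\mathrm{const}+[\mathsf r]+O(1/\Delta).
\]
Choosing first $\mathsf r$ small and then $\Delta$ large gives \eqref{eq:model}.

\paragraph{The low space.}
The operators $K^\sigma+tV^\sigma$, $0\le t\le1$, commute with all $R_x,G_x,B_x$ and with the two holonomies of $U$ around the torus. By Proposition \ref{prop:stab} and continuity in $t$, the low space of $H^g$ has $R_x=0$ and $G_x=B_x=1$, and contains one state for each holonomy $h\in\ZZ_m^2$. In such a sector we may fix the gauge. The Hamiltonian becomes the free fermion operator $\dG(\mathsf h\otimes\sigma_z)$ with boundary twist $2\pi h/m$, restricted to fermion numbers congruent to $nL^2$ modulo $m$. Its lowest state fills the negative bands of $\mathsf h$ with $A$ particles and the positive bands with $B$ particles. These bands have Chern numbers $\ell$ and $-\ell$, and the charge of the state is a fixed integer multiple of $L^2$.

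Now turn on $\theta$ in the uniform gauge, on the subspace where \eqref{eq:charge} holds at all sites. Summation by parts gives $\sum_xx\operatorname{div}E(x)=-\sum_lE_l\hat e_l$, where $\hat e_l$ is the direction of $l$. So the divergence in \eqref{eq:charge} is removed by one more diagonal unitary. Altogether, $H^\sigma_\theta$ is conjugate on this subspace, by $e^{i\theta\cdot F}$ with $F_1,F_2$ diagonal, to the gauge theory in which the two species feel uniform vector potentials $q_A\theta/L$ and $q_B\theta/L$. The $m^2$ corresponding Slater determinants span an invariant subspace that depends continuously on $\theta$. It is the low space at $\theta=0$, and hence for all $\theta$.

Conjugation by $e^{i\theta\cdot F}$ changes the curvature form by a multiple of $d\big(\Tr(\mathsf P_\theta F)\cdot d\theta\big)$. This integrates to zero, because $\mathsf P_\theta$ is periodic. The holonomy sectors are embedded independently of $\theta$, and the curvature of a Slater determinant is the sum of its one-particle curvatures. So a filled band with charge $q$ and curvature $\mathcal F(k)$ contributes, in the sector $h$,
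\[
\int_{[0,2\pi]^2}\frac{q^2}{L^2}\sum_{k\in(2\pi/L)\Lambda}\mathcal F\Big(k+\frac{2\pi h/m+q\theta}L\Big)d\theta\ \longrightarrow\ q^2\int_{[0,2\pi]^2}\mathcal F(k)\,dk
\]
as $L\to\infty$. The Chern number of the low space therefore tends to
\[
m^2(q_A^2-q_B^2)\,\ell=-8m\ell=m^2\sigma .
\]
Being an integer, it equals this value for large $L$. \qed

\appendix
\section{The Coulomb singularity and the Pauli principle}

\begin{lem}\label{lem:pauli}
Let $\mathsf S_1,\mathsf S_2$ be contractions from a one-particle space to $L^2(\RR^2)$, and let $c_j(z)=c(\mathsf S_j^*\delta_z)$. For every $R>0$,
\[
\iint_{|z-z'|\le R}\frac{\|c_1(z)c_2(z')\psi\|^2}{|z-z'|}\,dz\,dz'\le C_R\,\mathcal K,\qquad\mathcal K=\sum_{j=1,2}\big\langle\psi,\dG\big(\mathsf S_j^*(1-\nabla^2)\mathsf S_j\big)\psi\big\rangle .
\]
\end{lem}

\begin{proof}
By scaling take $R=1$. Split frequency space into the unit disc, labeled $k=0$, and the shells $2^{k-1}\le|p|<2^k$. Write $F(z,z')=c_1(z)c_2(z')\psi=\sum_kF_k$, where in $F_k$ the larger of the two frequencies lies in shell $k$.

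Since $\|c(f)\|=\|f\|$, the part of $c_j(z)$ with frequencies below $2^k$ has operator norm at most $2^k$. Apply this to the factor of lower frequency, after anticommuting it to the left. For any integrable $\vartheta\ge0$ we get
\[
\sum_k\iint\vartheta(z-z')\|F_k\|^2\le C\|\vartheta\|_1\mathcal K .
\]
Fix a Schwartz function $\vartheta\ge0$ with $\vartheta\ge1$ on the unit disc and with Fourier support in the unit disc. Put $\vartheta_j=\vartheta(2^j\cdot)$. By their Fourier supports, $F_k$ and $F_{k'}$ are orthogonal for the weight $\vartheta_j(z-z')$ when $k\ge\max(k',j)+2$. So each $k$ interacts with at most $j+3$ indices, and
\[
\iint\vartheta_j(z-z')\|F\|^2\le C(j+3)4^{-j}\mathcal K .
\]
Now sum over $j\ge0$, using $|z|^{-1}\le\sum_j2^{j+1}\vartheta_j(z)$ for $|z|\le1$.
\end{proof}

\section{The cluster expansion}

We use the following form of the Koteck\'y--Preiss theorem.

\begin{thm}[{\cite[Theorem 1]{Uel04}}]\label{thm:KP}
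On a finite set of polymers, let $z$ be a complex function and $\phi$ a symmetric complex function with $|\phi|\le1$ and $\phi(\gamma,\gamma)=0$. Suppose that some $a\ge0$ satisfies
\[
\sum_{\gamma'}|z(\gamma')|\,|\phi(\gamma,\gamma')-1|\,e^{a(\gamma')}\le a(\gamma)\qquad\text{for all }\gamma .
\]
Then the sum of $\prod z(\gamma)\prod\phi(\gamma,\gamma')$ over all sets of polymers equals
\[
\exp\Big(\sum_{k\ge1}\frac1{k!}\sum_{\gamma_1,\dots,\gamma_k}\prod_iz(\gamma_i)\sum_{\mathsf G}\prod_{ij\in\mathsf G}\big(\phi(\gamma_i,\gamma_j)-1\big)\Big),
\]
where $\mathsf G$ runs over connected graphs on $\{1,\dots,k\}$. The series over $k$ and the $\gamma_i$ converges absolutely. The absolute values of its terms containing a given $\gamma$ sum to at most $|z(\gamma)|e^{a(\gamma)}$.
\end{thm}

\begin{thebibliography}{BBDF21}\small
\bibitem[AS85]{AS85} Avron, J. E., Seiler, R.: Quantization of the Hall conductance for general, multiparticle Schr\"odinger Hamiltonians. Phys. Rev. Lett. \textbf{54} (1985).
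\bibitem[B+26]{B+26} Buck, K., Fefferman, C. L., G\'omez-Serrano, J., Hayat, A., Shapiro, J., Weinstein, M. I.: Double-wells in a strong magnetic field: absence of tunneling for infinitely many values of the coupling constant. arXiv:2609.21078.
\bibitem[BBDF21]{BBDF21} Bachmann, S., Bols, A., De Roeck, W., Fraas, M.: Rational indices for quantum ground state sectors. J. Math. Phys. \textbf{62} (2021).
\bibitem[BC94]{BC94} Berger, C. A., Coburn, L. A.: Heat flow and Berezin--Toeplitz estimates. Amer. J. Math. \textbf{116} (1994).
\bibitem[BDLT08]{BDLT08} Bravyi, S., DiVincenzo, D. P., Loss, D., Terhal, B. M.: Quantum simulation of many-body Hamiltonians using perturbation theory with bounded-strength interactions. Phys. Rev. Lett. \textbf{101} (2008).
\bibitem[Bha97]{Bha97} Bhatia, R.: Matrix Analysis. Springer (1997).
\bibitem[BHM10]{BHM10} Bravyi, S., Hastings, M. B., Michalakis, S.: Topological quantum order: stability under local perturbations. J. Math. Phys. \textbf{51} (2010).
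\bibitem[CMP18]{CMP18} Cubitt, T. S., Montanaro, A., Piddock, S.: Universal quantum Hamiltonians. Proc. Natl. Acad. Sci. USA \textbf{115} (2018).
\bibitem[DN26]{DN26} De Nittis, G.: Interacting framework for the free magnetic dynamics. arXiv:2611.25285.
\bibitem[FSW24]{FSW24} Fefferman, C. L., Shapiro, J., Weinstein, M. I.: Quantum tunneling and its absence in deep wells and strong magnetic fields. arXiv:2412.21100.
\bibitem[FSW25]{FSW25} Fefferman, C. L., Shapiro, J., Weinstein, M. I.: Magnetic double-wells: absence of tunneling. arXiv preprint (September 2025).
\bibitem[GMP17]{GMP17} Giuliani, A., Mastropietro, V., Porta, M.: Universality of the Hall conductivity in interacting electron systems. Commun. Math. Phys. \textbf{349} (2017).
\bibitem[Has19]{Has19} Hastings, M. B.: The stability of free Fermi Hamiltonians. J. Math. Phys. \textbf{60} (2019).
\bibitem[HM15]{HM15} Hastings, M. B., Michalakis, S.: Quantization of Hall conductance for interacting electrons on a torus. Commun. Math. Phys. \textbf{334} (2015).
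\bibitem[KF20]{KF20} Kapustin, A., Fidkowski, L.: Local commuting projector Hamiltonians and the quantum Hall effect. Commun. Math. Phys. \textbf{373} (2020).
\bibitem[Kit03]{Kit03} Kitaev, A. Yu.: Fault-tolerant quantum computation by anyons. Ann. Phys. \textbf{303} (2003).
\bibitem[Kli10]{Kli10} Klich, I.: On the stability of topological phases on a lattice. Ann. Phys. \textbf{325} (2010).
\bibitem[Lau83]{Lau83} Laughlin, R. B.: Anomalous quantum Hall effect: an incompressible quantum fluid with fractionally charged excitations. Phys. Rev. Lett. \textbf{50} (1983).
\bibitem[LBKS11]{LBKS11} Levin, M., Burnell, F. J., Koch-Janusz, M., Stern, A.: Exactly soluble models for fractional topological insulators in two and three dimensions. Phys. Rev. B \textbf{84} (2011).
\bibitem[LRY19]{LRY19} Lieb, E. H., Rougerie, N., Yngvason, J.: Local incompressibility estimates for the Laughlin phase. Commun. Math. Phys. \textbf{365} (2019).
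\bibitem[NTW85]{NTW85} Niu, Q., Thouless, D. J., Wu, Y.-S.: Quantized Hall conductance as a topological invariant. Phys. Rev. B \textbf{31} (1985).
\bibitem[NWY21]{NWY21} Nachtergaele, B., Warzel, S., Young, A.: Spectral gaps and incompressibility in a $\nu=1/3$ fractional quantum Hall system. Commun. Math. Phys. \textbf{383} (2021).
\bibitem[OT08]{OT08} Oliveira, R., Terhal, B. M.: The complexity of quantum spin systems on a two-dimensional square lattice. Quantum Inf. Comput. \textbf{8} (2008).
\bibitem[QWZ06]{QWZ06} Qi, X.-L., Wu, Y.-S., Zhang, S.-C.: Topological quantization of the spin Hall effect in two-dimensional paramagnetic semiconductors. Phys. Rev. B \textbf{74} (2006).
\bibitem[SV09]{SV09} Schuch, N., Verstraete, F.: Computational complexity of interacting electrons and fundamental limitations of density functional theory. Nature Phys. \textbf{5} (2009).
\bibitem[TSG82]{TSG82} Tsui, D. C., Stormer, H. L., Gossard, A. C.: Two-dimensional magnetotransport in the extreme quantum limit. Phys. Rev. Lett. \textbf{48} (1982).
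\bibitem[Uel04]{Uel04} Ueltschi, D.: Cluster expansions and correlation functions. Moscow Math. J. \textbf{4}, 511--522 (2004).
\bibitem[Yar06]{Yar06} Yarotsky, D. A.: Ground states in relatively bounded quantum perturbations of classical lattice systems. Commun. Math. Phys. \textbf{261} (2006).
\end{thebibliography}
\end{document}
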